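\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cS}{\mathcal S}
\newcommand{\bx}{\mathbf x}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Pf}{Pf}

\title[Smooth degenerate manifolds in the space of lattices]{Equidistribution and Birkhoff genericity of smooth degenerate manifolds in the space of lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

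\begin{document}

\begin{abstract}
We give a necessary and sufficient condition for equidistribution of translates of a smooth submanifold of a minimal horosphere in the space of unimodular lattices. The submanifold is assumed to be nondegenerate in its affine span, and the translating elements and base points are arbitrary. This extends a theorem of Shah and Yang on analytic submanifolds and one diagonal flow.

For every choice of positive weights, we also determine exactly when almost every point of the submanifold is Birkhoff generic. For equal weights this settles the critical case and the Liouville case, which Shah and Yang left open for affine subspaces.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
Let $n\ge3$, $G=\SL_n(\R)$, $\Gamma=\SL_n(\Z)$ and $X=G/\Gamma$, with invariant probability measure $\mu_X$. Margulis \cite{Mar02} asked how the translates $gY$ of a submanifold $Y$ of a homogeneous space are distributed as $g\to\infty$. Diophantine approximation of one linear form leads to submanifolds of orbits of the group of matrices
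\[
u(x)=\begin{pmatrix}1&x\\0&I_{n-1}\end{pmatrix},\qquad x=(x_2,\dots,x_n)\in\R^{n-1}.
\]

For analytic curves lying in no proper affine subspace, Shah proved equidistribution under $g_t=\diag(e^{(n-1)t},e^{-t},\dots,e^{-t})$ in \cite{Sha09}, and under weighted flows in \cite{Sha10}. These results were extended to other groups by Yang \cite{Yan20}, and to sufficiently differentiable nondegenerate maps by Shah and Yang \cite{SY18,SY22}. Lines in the plane were treated in \cite{KSSY}. For every $n$ and every \emph{analytic} submanifold, Shah and Yang \cite[Theorem 1.2]{SY24} showed that the $g_t$-translates equidistribute unless the affine span meets one of three obstructions. These come from rational hyperplanes, from number fields, and from symplectic forms. They point out that their method does not cover smooth degenerate submanifolds.

One can also ask whether almost every single trajectory equidistributes, that is, whether almost every point is \emph{Birkhoff generic}. Following work of Chaika and Eskin \cite{CE15} and of Shi \cite{Shi20}, Solan and Wieser \cite{SW} proved this for nondegenerate analytic curves and unweighted flows. They posed the smooth case as a problem. Recently Shah and Yang \cite{SY26} proved it for $g_t$ and affine subspaces, under two hypotheses: the Diophantine exponent of the subspace is less than $n-1$, and the subspace is not approximable to every order by certain subspaces defined over a number field. They observed that genericity fails if the exponent exceeds $n-1$, or if the subspace is contained in one of the latter subspaces. The cases in between remained open.

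In this paper we give exact criteria for both problems, for smooth submanifolds and all positive weights.

\subsection{Statement of the main results}
Let $\cL\subset\R^{n-1}$ be an affine subspace of dimension $d-1\ge1$, with direction space $\cL_0$. Let $B$ be an open subset of a Euclidean space. Throughout, $\phi\colon B\to\cL$ is \emph{nondegenerate in $\cL$}: it is $C^\ell$ for some $\ell\ge2$, and at almost every point its partial derivatives of orders $1,\dots,\ell$ span $\cL_0$. Every nonconstant analytic map on a ball is nondegenerate in its affine span. Let $\lambda$ be an absolutely continuous probability measure on $B$.

Let $\cV$ consist of the nonzero elements of $\bigwedge^k\Z^n$, $1\le k\le n-1$, and the nonscalar integer $n\times n$ matrices. The group $G$ acts on matrices by $g\cdot\theta=g\theta g^{-1}$. Fix a closed ball $B_\cL$ in $\cL$, and put
\[
\delta(g,h)=\min_{v\in\cV}\ \sup_{x\in B_\cL}\|gu(x)h\cdot v\|\qquad(g,h\in G).
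\]
The vector $gu(x)h\cdot v$ is a polynomial of degree at most two in $x$, so changing the ball changes $\delta$ by a bounded factor.

\begin{thm}\label{thm:A}
Let $(g_i)$ and $(h_i)$ be any sequences in $G$. The images of $\lambda$ under the maps $s\mapsto g_iu(\phi(s))h_i\Gamma$ converge weak-$^*$ to $\mu_X$ if and only if $\delta(g_i,h_i)\to\infty$.
\end{thm}

In particular, equidistribution depends on $\cL$ but not on $\phi$. Hence \cite[Theorem 1.2]{SY24} holds, with the same three conditions, for every map that is nondegenerate in $\cL$.

We next make the criterion explicit for the flows
\[
a_t=\diag(e^t,e^{-r_2t},\dots,e^{-r_nt}),\qquad r_j>0,\quad r_2+\dots+r_n=1.
\]
Equal weights give $g_t$, up to a change of speed. Choose coordinates on $\cL$ greedily among $x_2,\dots,x_n$, in order of decreasing weight. After permuting the coordinates together with their weights, we have
\begin{equation}\label{eq:echelon}
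\cL=\{(\bx,(1,\bx)A):\bx\in\R^{d-1}\},\qquad A_{jk}=0\ \text{ if }j\ge2\text{ and }r_k>r_j,
\end{equation}
where $A=(A_{jk})_{1\le j\le d<k\le n}$. Put $r_1=\max(r_2,\dots,r_d)$ and
\begin{gather*}
u_A=\begin{pmatrix}I_d&A\\0&I_{n-d}\end{pmatrix},\qquad
\tilde a_t=\diag(e^tI_d,e^{-r_{d+1}t},\dots,e^{-r_nt}),\\
\hat a_t=\diag(e^{r_1t},\dots,e^{r_nt}).
\end{gather*}
If $d=n$, then $u_A=I_n$. Let $\Theta$ be the set of integer $n\times n$ matrices whose minimal polynomial is irreducible over $\Q$ and has degree at least two. Write $|\cdot|$ for the supremum norm. For $t,C>0$, consider the following conditions.
\begin{itemize}
\item[(I)] There is a nonzero $v=(\mathbf p,\mathbf q)\in\Z^d\times\Z^{n-d}$ with $|\tilde a_tu_Av|\le C$; that is, $|A\mathbf q+\mathbf p|\le Ce^{-t}$ and $|q_k|\le Ce^{r_kt}$ for $k>d$.
\item[(II)] There are $\theta\in\Theta$ and a real eigenvalue $\beta$ of $\theta$ with
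$|\tilde a_t(u_A\theta u_A^{-1}-\beta)\hat a_t|\le C$.
\item[(III)] $n$ is even, $d=2$, and there is $\varpi\in\bigwedge^2\Z^n$ with nonzero Pfaffian such that, for all $j<k$, the coordinate $|(u_A\varpi)_{jk}|$ is at most $Ce^{(r_k-1)t}$ if $j\le2$, and at most $Ce^{(r_j+r_k)t}$ if $j>2$.
\end{itemize}
Let $\lambda_\phi$ be the image of $\lambda$ under $s\mapsto u(\phi(s))\Gamma$.

\begin{thm}\label{thm:B}
The translates $a_t\lambda_\phi$ converge to $\mu_X$ as $t\to\infty$ if and only if, for every $C$, the set of $t$ satisfying \textup{(I)}, \textup{(II)} or \textup{(III)} is bounded.
\end{thm}

A point $y\in X$ is \emph{generic} if $\frac1T\int_0^Tf(a_ty)\,dt\to\int f\,d\mu_X$ for all $f\in C_c(X)$. We call $\cL$ \emph{extremal} if, for each $\eps>0$ and all large $t$, we have $|\tilde a_tu_Av|>e^{-\eps t}$ for every nonzero $v\in\Z^n$. For equal weights and $d<n$ this means $\omega(A)\le n-1$. Here $\omega(A)$ is the supremum of the $\omega$ for which $|A\mathbf q+\mathbf p|\le|\mathbf q|^{-\omega}$ has infinitely many integer solutions. We also need the arithmetic condition of \cite{SY24}:
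\begin{itemize}
\item[(K)] $n=mr$ with $m\ge2$, and $\cL$ lies in an affine subspace of dimension $r-1$ defined over a number field $K\subset\R$ of degree $m$.
\end{itemize}

\begin{thm}\label{thm:C}
For any positive weights, the following are equivalent.
\begin{enumerate}
\item $u(\phi(s))\Gamma$ is generic for almost every $s\in B$.
\item $u(x)\Gamma$ is generic for at least one $x\in\cL$.
\item $\frac1T\int_0^Ta_t\lambda_\phi\,dt\to\mu_X$ as $T\to\infty$.
\item $\cL$ is extremal, and for every $C$ the set of $t$ satisfying \textup{(II)} has density zero.
\end{enumerate}
For equal weights and $d<n$, condition \textup{(4)} holds if and only if $\omega(A)\le n-1$ and \textup{(K)} fails. If $d=n$, then for any positive weights and every $h\in G$, the point $u(\phi(s))h\Gamma$ is generic for almost every $s$.
\end{thm}

Thus both hypotheses of \cite{SY26} can be replaced by the sharp ones. The last assertion answers the question of \cite{SW} on smooth curves in the case of one linear form. By Lemma~\ref{lem:II}, condition (II) fails for large $t$ if $n$ is prime, if $d>n/2$, or if the smallest of $r_2,\dots,r_n$ occurs only once. In these cases (4) is just extremality.

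The usual linearization technique \cite{DM93} needs growth estimates for polynomials in $\phi$, and these are not available for smooth maps. We use instead that every limit measure is invariant under transvections. A proper rational subgroup containing transvections fixes a vector of one of three types, which correspond to the obstructions found in \cite{SY24}. The size of each such vector is controlled by a product of norms of \emph{affine} functions of $\phi$. This leads to an avoidance estimate with a power saving (Proposition~\ref{prop:avoid}), which serves for all three theorems. Our use of auxiliary diagonal matrices in that estimate is in the spirit of \cite{BKM}. In Section~\ref{sec:birk}, the separation of scales at $e^{\sqrt t}$ follows \cite{SW}, and the correlation estimate follows \cite{CE15}. We obtain no rate of convergence, and we do not treat systems of several linear forms.

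\subsection{An application to Dirichlet improvability}

\begin{cor}\label{cor:D}
Let $\mathcal T\subset[0,\infty)$ be unbounded. If $\delta(a_t,I_n)$ is unbounded on $\mathcal T$, then $\{a_tu(\phi(s))\Gamma:t\in\mathcal T\}$ is dense in $X$ for almost every $s$. Otherwise $\{a_tu(x)\Gamma:t\in\mathcal T\}$ is dense for no $x\in\cL$. If $\cL$ is a hyperplane not defined over $\Q$ and $\mathcal T=[0,\infty)$, the first alternative holds for all positive weights.
\end{cor}

For $\eps<1$, the lattices with no nonzero vector of supremum norm at most $\eps$ form a nonempty open set. So in the first alternative, for almost every $s$ and every $\eps<1$, there are arbitrarily large $t\in\mathcal T$ for which
\[
|p+\mathbf q\cdot\phi(s)|\le\eps e^{-t},\qquad |q_k|\le\eps e^{r_kt}\quad(2\le k\le n)
\]
has no nonzero integer solution. In other words, the weighted Dirichlet theorem cannot be improved for $\phi(s)$. For lines in the plane and equal weights, the assertion about hyperplanes is due to \cite{KSSY}.

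\subsection{Notation}
We write $\|\cdot\|$ for Euclidean norms on exterior powers and for the operator norm on matrices, and $|Q|$ for the Lebesgue measure of a set $Q$. The standard basis is $e_1,\dots,e_n$, with dual basis $e_1^*,\dots,e_n^*$. For a vector $\zeta$ and a covector $\eta$, the matrix $\zeta\otimes\eta$ sends $v$ to $\eta(v)\zeta$, and $\iota_\eta$ is contraction with $\eta$. Constants in $\ll$ and $\asymp$ may depend on $n$, $\phi$, the weights and the cube $Q_0$ chosen below, but never on the translating elements.

\section{Good functions in linear representations}

In this section we introduce the three types of vectors and estimate their sizes along $\phi$.

Let $\cE$ be the set of nonzero decomposable elements of $\bigwedge^k\Z^n$, $1\le k\le n-1$. Let $\Omega$ be the set of primitive elements of $\bigwedge^2\Z^n$ with nonzero Pfaffian; it is empty for odd $n$. Put $\cO=\cE\cup\Theta\cup\Omega\subset\cV$. For $\cS\subset\cV$, define $\delta_\cS(g,h)$ like $\delta(g,h)$, with the minimum taken over $\cS$.

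\subsection{Good functions}
A function $F\ge0$ is \emph{$(C,\alpha)$-good} if
\[
|\{s\in Q:F(s)<\eps\sup\nolimits_QF\}|\le C\eps^\alpha|Q|
\]
for all cubes $Q$ in its domain and all $\eps>0$. This implies
\begin{equation}\label{eq:doubling}
\sup\nolimits_QF\ll(|Q|/|Q'|)^{1/\alpha}\sup\nolimits_{Q'}F\qquad(Q'\subset Q).
\end{equation}
Maxima of good functions are good, and so are functions comparable to good ones. Given at most $n$ good functions $F_j$, the sets $\{F_j<\eps\sup_QF_j\}$ cannot cover $Q$ if $\eps$ is a small constant. Hence
\begin{equation}\label{eq:prod}
\sup\nolimits_Q\prod F_j\asymp\prod\sup\nolimits_QF_j,
\end{equation}
and the product is good with exponent $\alpha/n$.

By \cite[Proposition 3.4]{KM98}, each point at which the derivatives of $\phi$ span $\cL_0$ has a neighbourhood on which the functions $|f\circ\phi|$, with $f$ affine, are good with uniform constants. Call a closed cube $Q_0$ \emph{admissible} if the $3^n$-fold dilate of its circumscribed ball lies in such a neighbourhood. Fix an admissible $Q_0$. From now on $\Phi$ denotes a map of the form $\Phi(s)=gu(\phi(s))h$ with $g,h\in G$. For a cube $Q\subset Q_0$, put
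\[
\|v\|_{\Phi,Q}=\sup_{s\in Q}\|\Phi(s)\cdot v\|,\qquad \Delta_\cS(\Phi,Q)=\min_{v\in\cS}\|v\|_{\Phi,Q}.
\]
For $w\in\bigwedge^k\C^n$ we have
\begin{equation}\label{eq:transv}
(I_n+\zeta\otimes\eta)w=w+\zeta\wedge\iota_\eta w.
\end{equation}
So $u(x)w$ is affine in $x$, and the functions $\|\Phi(s)w\|$ are uniformly good. We fix $\alpha>0$ that also serves for products of up to $n$ of them. The nondivergence theorem \cite[Theorem 5.2]{KM98} gives the following: if $\Delta_\cE(\Phi,Q)\ge1$, then
\begin{equation}\label{eq:KM}
|\{s\in Q:\Phi(s)\Z^n\text{ has a nonzero vector of norm}<\eps\}|\ll\eps^\alpha|Q|.
\end{equation}

\subsection{Heights}
For $v\in\cE\cup\Omega$, put $F_v(g)=\|gv\|$. A matrix $\theta\in\Theta$ is diagonalizable over $\C$. Choose Pl\"ucker vectors $w_\beta$ of its eigenspaces with $\|\bigwedge_\beta w_\beta\|=1$, and put $F_\theta(g)=\prod_\beta\|gw_\beta\|$.

\begin{lem}\label{lem:height}
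If $\theta\in\Theta$ has minimal polynomial $p$, then
\[
\|g\cdot\theta\|\ll_pF_\theta(g)\ll_p\|g\cdot\theta\|^{n^2}.
\]
The functions $F_v\circ\Phi$, $v\in\cO$, are uniformly good, and for cubes $Q\subset Q_0$,
\begin{equation}\label{eq:compare}
\sup_{x\in B_\cL}F_v(gu(x)h)\ll(|Q_0|/|Q|)^{1/\alpha}\sup\nolimits_QF_v\circ\Phi.
\end{equation}
\end{lem}

\begin{proof}
Let the columns of $P$ be orthonormal bases of the eigenspaces of $g\cdot\theta$. Then $P$ is bounded and $F_\theta(g)=|\det P|^{-1}$. Hence $\|g\cdot\theta\|\ll_p\|P^{-1}\|\ll F_\theta(g)$. The spectral projections are fixed polynomials in $g\cdot\theta$ of degree less than $n$, and $\|g\cdot\theta\|\ge1$. So $\|P^{-1}\|\ll_p\|g\cdot\theta\|^{n-1}$, which gives the upper bound.

Each $F_v\circ\Phi$ is a product of at most $n$ good factors. The set $\phi(Q_0)$ spans $\cL$ affinely, so the supremum of each factor over $B_\cL$ is at most a constant times its supremum over $\phi(Q_0)$. Now apply \eqref{eq:prod} and \eqref{eq:doubling}.
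\end{proof}

A bound on $\|g\cdot\theta\|$ bounds the eigenvalues of $\theta$, and so leaves finitely many possibilities for $p$. We use this repeatedly.

\begin{lem}\label{lem:endo}
Let $Q\subset Q_0$ be a cube.
\begin{enumerate}
\item If $\psi$ is a nonzero singular integer matrix, then $\Delta_\cE(\Phi,Q)\ll1+\|\psi\|_{\Phi,Q}^n$.
\item For each $R$ there is $R'$, independent of $\Phi$ and $Q$, with the following property. If two nonproportional elements of $\Omega$ satisfy $\|\cdot\|_{\Phi,Q}\le R$, then $\Delta_{\cE\cup\Theta}(\Phi,Q)\le R'$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $k$ be the rank of $\psi$. Identify the dual of $\bigwedge^k\R^n$ with $\bigwedge^{n-k}\R^n$. Then $\bigwedge^k\psi=w\otimes w'$ with $w,w'\in\cE$. So $\|\Phi(s)w\|\,\|\Phi(s)w'\|\ll\|\Phi(s)\cdot\psi\|^k$, and \eqref{eq:prod} applies.

(2) Regard the two elements $\varpi,\varpi'$ as skew matrices. Then $\psi=\Pf(\varpi)\varpi'\varpi^{-1}$ is a nonscalar integer matrix. It is an equivariant polynomial function of $(\varpi,\varpi')$, so $\|\psi\|_{\Phi,Q}\ll_R1$. If $\psi\in\Theta$ we are done. Otherwise let $q$ be a monic irreducible factor of its minimal polynomial. The coefficients of $q$ are integers bounded in terms of $R$, and $q(\psi)$ is nonzero and singular. Apply (1).
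\end{proof}

\section{Consequences of boundedness on small cubes}

In this section we show that few small subcubes can carry a bounded vector, unless that vector has controlled size on the large cube. Let $Q\subset Q_0$ be a cube, and let $\cJ$ be one generation of its dyadic subcubes. We begin with a form of the covering argument of \cite{DM93}.

\begin{lem}\label{lem:cover}
Let $\{F_v\}$ be a family of $(C,\alpha)$-good functions on $Q$, and let $0<R_0<R$. Suppose that at each point only finitely many $F_v$ are at most $R$. Call $J\in\cJ$ \emph{crowded} if $\sup_JF_v\le R$ for more than $n$ indices $v$. Consider the uncrowded $J$ for which some $v$ satisfies $\sup_JF_v\le R_0$ and $\sup_QF_v>R$. Their total measure is $\ll(R_0/R)^\alpha|Q|$.
\end{lem}

\begin{proof}
Consider the pairs $(v,J')$ such that $\sup_QF_v>R$ and $J'$ is a maximal dyadic cube on which $F_v\le R$, of size at least that of the cubes in $\cJ$. There are finitely many. Applying \eqref{eq:doubling} to the parent of $J'$ gives $\sup_{J'}F_v\gg R$. Hence
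\[
|\{s\in J':F_v(s)\le R_0\}|\ll(R_0/R)^\alpha|J'|.
\]
List the pairs by nonincreasing size of $J'$. The \emph{level} of a pair is the number of earlier pairs whose cube contains its own. Cubes of pairs with the same level have disjoint interiors. Distinct pairs with nested cubes have distinct indices $v$, so a pair of level at least $n$ contains only crowded cubes. Sum the displayed estimate over the levels $0,\dots,n-1$.
\end{proof}

We say that $(Q,\cJ)$ is \emph{$L$-stretched} by $\Phi$ if there are a unit vector $\zeta$ and a unit covector $\eta$ with the following property. For each $J\in\cJ$ and $s\in J$ there is $s'\in J$ such that
\begin{equation}\label{eq:stretch}
\Phi(s')\Phi(s)^{-1}=I_n\pm\zeta\otimes\eta',\qquad\|\eta'-L\eta\|\le1.
\end{equation}

\begin{prop}\label{prop:avoid}
For each $R_0\ge1$ there are $L_0,\gamma>0$, independent of $\Phi$, $Q$ and $\cJ$, such that the following holds. Suppose that $L\ge L_0$, that $(Q,\cJ)$ is $L$-stretched by $\Phi$, and that $\Delta_\cE(\Phi,Q)\ge L$. Then all but a proportion $L^{-\gamma}$ of the cubes $J\in\cJ$ satisfy:
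\begin{enumerate}
\item $\Delta_\cE(\Phi,J)>R_0$;
\item every $\theta\in\Theta$ with $\|\theta\|_{\Phi,J}\le R_0$ has $\|\theta\|_{\Phi,Q}\le L$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Put $\Lambda=L^{1/(2n)}$ and $R=\Lambda^{1/2}$. We show that the proportion of $J$ with $\Delta_\cE(\Phi,J)\le R$ is $\ll L^{-\alpha/(4n^2)}$.

Let $w_0\in\cE$ have degree $k$ and satisfy $\|w_0\|_{\Phi,J}\le R$. Let $s\in J$ and $w=\Phi(s)w_0$. By \eqref{eq:transv} and \eqref{eq:stretch},
$\|\zeta\wedge\iota_\eta w\|\le3R/L$. The vector $\iota_\eta w$ is zero, or is decomposable and represents a subspace of the one represented by $w$. Comparing the distances from $\zeta$ to these two subspaces gives
\[
\|\zeta\wedge w\|\,\|\iota_\eta w\|\le\|w\|\,\|\zeta\wedge\iota_\eta w\|\le3R^2/L.
\]
So one of $\|\iota_\eta w\|$ and $\|\zeta\wedge w\|$ is at most $2R\Lambda^{-n}$.

Let $D_1\in G$ act by $\Lambda^{-1}$ on $\ker\eta$ and by $\Lambda^{n-1}$ on its orthogonal complement. Let $D_2\in G$ act by $\Lambda^{1-n}$ on $\zeta$ and by $\Lambda$ on $\zeta^\perp$. Then
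\[
\|D_1w\|\le\Lambda^{-k}\|w\|+\Lambda^{n-k}\|\iota_\eta w\|,\qquad
\|D_2w\|\le\Lambda^{k-n}\|w\|+\Lambda^k\|\zeta\wedge w\|.
\]
Thus $\|D_jw\|\le3\Lambda^{-1/2}$ for $j=1$ or $j=2$. By Minkowski's theorem, $D_j\Phi(s)\Z^n$ has a nonzero vector of norm $\ll\Lambda^{-1/(2n)}$. On the other hand, $\Delta_\cE(D_j\Phi,Q)\ge\Lambda^{-n}L\ge1$. The claim follows from \eqref{eq:KM}, applied to $D_1\Phi$ and $D_2\Phi$.

(2) Only finitely many minimal polynomials $p$ can occur; fix one. Constants may now depend on $p$ and $R_0$. Put $R_1=L^{1/(8n^2)}$. If $\theta$ violates (2) on $J$ and $L$ is large, then $\sup_JF_\theta\circ\Phi\ll1$ and $\sup_QF_\theta\circ\Phi>R_1$ by Lemma~\ref{lem:height}. Apply Lemma~\ref{lem:cover}, with upper threshold $R_1$, to the functions $F_\theta\circ\Phi$ with minimal polynomial $p$. By the first part, it remains to show that $\Delta_\cE(\Phi,J)\le R$ for every crowded $J$.

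Fix $s,s'\in J$ as in \eqref{eq:stretch}, and put $N=\pm\zeta\otimes\eta'$. Suppose that $\sup_JF_\theta\circ\Phi\le R_1$. Then $\theta_0=\Phi(s)\cdot\theta$ and $\theta_1=\Phi(s')\cdot\theta$ have norms $\ll R_1$, and
\[
N\theta_0-\theta_1N=\theta_1-\theta_0.
\]
Composing on the left with the projection onto $\zeta^\perp$ shows that $\theta_1\zeta=\beta'\zeta+O(R_1/L)$ for some real $\beta'\ll R_1$. Since $p(\theta_1)=0$, we get $p(\beta')=O(R_1^n/L)$. The roots of $p$ are simple, so
\[
\theta_1\zeta=\beta\zeta+O(R_1^n/L)
\]
for some root $\beta$ of $p$.

If $J$ is crowded, two distinct such matrices $\theta$ give the same root. Their difference $\psi$ satisfies $\|\psi\|_{\Phi,J}\ll R_1$ and $\|(\Phi(s')\cdot\psi)\zeta\|\ll R_1^n/L$. Thus the integer $\det\psi$ is $O(R_1^{2n}/L)$, so it vanishes for large $L$. Lemma~\ref{lem:endo}(1) gives $\Delta_\cE(\Phi,J)\ll R_1^n=R^{1/2}$, which suffices.
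\end{proof}

\section{Interpretation in terms of Diophantine conditions}

In this section we compute the norms that define $\delta(a_t,I_n)$ for $t\ge0$. Put
\[
c=\min_jr_j,\qquad\langle v\rangle_t=\sup_{x\in B_\cL}\|a_tu(x)\cdot v\|,\qquad\delta_\cS(t)=\delta_\cS(a_t,I_n),\qquad\bar v=u_A\cdot v.
\]
Let $z=I_n-\sum_{2\le j\le d<k}A_{jk}\,e_j\otimes e_k^*$. Then
\begin{equation}\label{eq:factor}
u(\bx,(1,\bx)A)=z\,u(\bx,0)\,u_A.
\end{equation}
By \eqref{eq:echelon}, the matrices $a_tz^{\pm1}a_{-t}$ are bounded for $t\ge0$. Hence $\langle v\rangle_t$ is comparable to the largest coefficient of the polynomial $\bx\mapsto a_tu(\bx,0)\cdot\bar v$.

\subsection{Exterior powers}
Let $I\subset\{1,\dots,n\}$ have size $k$, with $1\le k\le n-1$. If $I\subset\{d+1,\dots,n\}$, put $\chi_I=-\sum_{j\in I}r_j$. Otherwise put $\chi_I=1-\sum_{j\in I\setminus\{j_I\}}r_j$. Here $j_I=1$ if $1\in I$, and otherwise $j_I$ is an index of largest weight in $I\cap\{2,\dots,d\}$. We have $c\le|\chi_I|\le1$, and $\chi_I$ is negative exactly in the first case. By \eqref{eq:transv}, for $w\in\bigwedge^k\R^n$,
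\begin{equation}\label{eq:wedge}
\langle w\rangle_t\asymp|w|_t:=\max_Ie^{\chi_It}|\bar w_I|.
\end{equation}
In particular, $|v|_t=|\tilde a_tu_Av|$ for $v\in\R^n$.

The next lemma is a weighted form of the reduction to the standard representation in \cite[Section 4.1]{SY24}. The unweighted statement is attributed there to Simmons and to Breuillard.

\begin{lem}\label{lem:descent}
There is $c_0>0$ with the following property. If $w\in\cE$ has degree $k$ and $|w|_t<c_0e^{ct}$, then there are $t'\in[0,t]$ and a nonzero $v\in\Z^n$ such that
\[
|v|_{t'}\le n\bigl(e^{-c(t-t')}|w|_t\bigr)^{1/k}.
\]
\end{lem}

\begin{proof}
Take $c_0=\min_{w\in\cE}|w|_0$. Let $w^+(t)$ and $w^-(t)$ be the maxima in \eqref{eq:wedge} over positive and over negative $\chi_I$, respectively. The hypothesis implies $w^+(0)<w^-(0)$. Let $t'\le t$ be maximal with $w^+(t')\le w^-(t')$. Either $t'=t$ or equality holds at $t'$, so
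\[
w^-(t')=|w|_{t'}\le e^{-c(t-t')}|w|_t.
\]
Let $I\subset\{d+1,\dots,n\}$ realize $w^-(t')$, and let $E$ be the subspace represented by $w$. If $I'$ has at most one index $\le d$, the $I'$-coordinate of $\tilde a_{t'}\bar w$ is $e^{\chi_{I'}t'}\bar w_{I'}$. By Cramer's rule, every coordinate on $\tilde a_{t'}u_AE$ is therefore a combination of the coordinates in $I$, with coefficients of absolute value at most $1$. The projection of $\tilde a_{t'}u_A(E\cap\Z^n)$ to those coordinates has covolume at most $w^-(t')$. Apply Minkowski's theorem to this projection.
\end{proof}

\subsection{Matrices}
Let $\theta$ be a matrix and put $\psi=\bar\theta-\bar\theta_{11}I_n$. Set $x_k=0$ for $k>d$, and let sums run over $2\le j\le d$. The entries of $a_tu(\bx,0)\cdot\psi$ in a column $k\ge2$ are
\begin{align}
&e^{(1+r_k)t}\Bigl(\psi_{1k}+\sum x_j\psi_{jk}-x_k\sum x_j\psi_{j1}\Bigr)&&\text{in row }1,\notag\\
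&e^{(r_k-r_j)t}(\psi_{jk}-\psi_{j1}x_k)&&\text{in row }j\ge2.\label{eq:entry}
\end{align}
The first column has the entries $\sum x_j\psi_{j1}$ and $e^{-(1+r_j)t}\psi_{j1}$. Comparing coefficients, we obtain
\begin{equation}\label{eq:matrix}
\langle\theta\rangle_t\asymp|\bar\theta_{11}|+N_t(\theta,\bar\theta_{11}),\qquad\text{where }N_t(\theta,\beta)=|\tilde a_t(\bar\theta-\beta)\hat a_t|.
\end{equation}
The $(j,k)$ term of $N_t$ carries the factor $e^{(1+r_k)t}$ if $j\le d$, and $e^{(r_k-r_j)t}$ if $j>d$.

\begin{lem}\label{lem:eigen}
Let $\theta\in\Theta$ have minimal polynomial $p$. For every real $\beta$ we have $\langle\theta\rangle_t\ll|\beta|+N_t(\theta,\beta)$. Conversely, suppose that $\langle\theta\rangle_t\le R$, where $1\le R\le e^{t/n}$ and $t$ is large in terms of $p$. Then $N_t(\theta,\beta)\ll_pR^n$ for some real eigenvalue $\beta$ of $\theta$.
\end{lem}

\begin{proof}
We have $|\tilde a_t\hat a_t|=e^{(1+r_1)t}$ and $|\bar\theta_{11}-\beta|\le e^{-(1+r_1)t}N_t(\theta,\beta)$. With \eqref{eq:matrix}, this gives the first assertion.

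For the second, put $\theta^\sharp=\hat a_t^{-1}\bar\theta\hat a_t$. By \eqref{eq:matrix}, $\theta^\sharp=O(R)$, and the first row of $\theta^\sharp-\bar\theta_{11}I_n$ is $O(Re^{-(1+r_1)t})$. Since $p(\theta^\sharp)=0$, the real number $\bar\theta_{11}$ lies within $O_p(R^ne^{-(1+r_1)t})$ of a root $\beta$ of $p$. This root is real for large $t$, and the bound follows.
\end{proof}

In (II) we may subtract an integer from $\theta$ and so assume $0\le\beta<1$. Thus, for large $t$, condition (II) is equivalent to a bound on $\delta_\Theta(t)$, up to changing the constant.

\begin{lem}\label{lem:II}
Suppose that, for some $C$, condition \textup{(II)} holds for an unbounded set of $t$. Then $n=mr$ with $m\ge2$ and $r\ge d$, and the smallest of $r_2,\dots,r_n$ occurs at least twice. If the weights are equal, then \textup{(K)} holds.

Conversely, suppose that the weights are equal and \textup{(K)} holds. Then either $\cL$ is not extremal, or \textup{(II)} holds for some $C$ and all $t$.
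\end{lem}

\begin{proof}
Take $0\le\beta<1$. The matrices $\theta^\sharp$ are bounded. Along a subsequence they converge, and $\beta$ and the minimal polynomial $p$ are constant. Let $m=\deg p$. The limit has characteristic polynomial $p^{n/m}$, and its first $d$ rows are those of $\beta I_n$. Hence $r=n/m\ge d$.

Suppose that the smallest weight occurs only at the index $j\ge2$. By \eqref{eq:echelon}, row $j$ of $u_A$ is $e_j^*$. The off-diagonal entries in row $j$ of $\bar\theta$ tend to zero, so the same is true for $\theta$. These entries are integers and eventually vanish. Then $\theta$ has a rational eigenvalue, which is impossible.

If the weights are equal, then $\theta^\sharp=\bar\theta$, so $\theta$ is constant along a subsequence. The first $d$ rows of $u_A$ then lie in the left $\beta$-eigenspace of $\theta$. This space has dimension $r$ and is defined over $\Q(\beta)$, which gives (K).

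Conversely, assume (K). Let $E$ be an $r$-dimensional space of row vectors, defined over $K$, containing $(1,x)$ for all $x\in\cL$. If the $m$ conjugates $\sigma E$ do not span $\C^n$, they are annihilated by a nonzero $v\in\Z^n$. Then $|v|_t\ll e^{-ct}$, and $\cL$ is not extremal. Otherwise $\C^n=\bigoplus\sigma E$. Choose $\beta$ with $K=\Q(\beta)$, and let $\theta$ act on $\sigma E$ by $\sigma(\beta)$. This matrix is rational. After scaling $\beta$ by an integer, we have $\theta\in\Theta$, and $N_t(\theta,\beta)$ is independent of $t$.
\end{proof}

\section{Sharp conditions for equidistribution}

In this section we prove Theorems~\ref{thm:A} and~\ref{thm:B}, and Corollary~\ref{cor:D}.

\subsection{Measures invariant under transvections}
We use the following classification. An irreducible Lie subalgebra of $\mathfrak{sl}_n(\C)$ that contains a nilpotent matrix of rank one is $\mathfrak{sl}_n(\C)$ or a conjugate of $\mathfrak{sp}_n(\C)$. This goes back to Cartan; see \cite{GQS}. It also follows from \cite[Appendix A]{SY24}: the subalgebra is semisimple, and by the Jacobson--Morozov theorem it contains a copy of $\mathfrak{sl}_2$ acting as a $2\times2$ block.

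\begin{lem}\label{lem:ratner}
Let $W=\{I_n+\zeta\otimes\eta:\eta\in\Xi\}$, where $\zeta\ne0$ and $\Xi$ is a nonzero space of covectors vanishing on $\zeta$. Let
\[
Y=\{g\Gamma:g\cdot v\text{ is fixed by }W\text{ for some }v\in\cO\}.
\]
If $\mu$ is a $W$-invariant probability measure on $X$ and $\mu(Y)=0$, then $\mu=\mu_X$.
\end{lem}

\begin{proof}
We may assume that $\mu$ is ergodic. By Ratner's theorem \cite{Rat91}, $\mu$ is the homogeneous measure on a closed set $gH\Gamma/\Gamma$. Here $H$ is a closed connected group containing $W'=g^{-1}Wg$, and $H\cap\Gamma$ is a lattice in $H$. We may choose $g\Gamma\notin Y$, so that $W'$ fixes no element of $\cO$. By the Borel density theorem (see \cite{Sha91}), the Zariski closure of $H\cap\Gamma$ contains every one-parameter unipotent subgroup of $H$, and hence contains $W'$. Let $\mathfrak h$ be the Lie algebra of this $\Q$-group.

If $\mathfrak h$ preserved a proper nonzero rational subspace, the unipotent group $W'$ would fix its Pl\"ucker vector. So $\Q^n$ is irreducible, and the rational commutant of $\mathfrak h$ is a division algebra. A nonscalar element of the commutant would have a multiple in $\Theta$, fixed by $W'$. Thus the commutant is $\Q$, and $\mathfrak h$ acts irreducibly on $\C^n$ by the Jacobson density theorem. If $\mathfrak h_\C$ were symplectic, its invariants in $\bigwedge^2\C^n$ would form a rational line containing an element of $\Omega$. Therefore $\mathfrak h_\C=\mathfrak{sl}_n(\C)$.

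So $H\cap\Gamma$ is Zariski dense. It normalizes the nonzero Lie algebra of $H$, which is therefore an ideal. Hence $H=G$.
\end{proof}

\subsection{Shrinking cubes}
For a sequence $(g_i)$ in $G$, write
\begin{equation}\label{eq:expand}
g_iu(y)g_i^{-1}=I_n+M_i\,\zeta_i\otimes\xi_i(y)\qquad(y\in\cL_0).
\end{equation}
Here $M_i>0$, $\zeta_i$ is a unit vector, and $\xi_i$ is a linear map from $\cL_0$ to the covectors vanishing on $\zeta_i$. Normalizing $\xi_i$ and passing to a subsequence, we can always arrange that
\begin{equation}\label{eq:conv}
\zeta_i\to\zeta,\qquad\xi_i\to\xi\ne0.
\end{equation}
For the flow $a_t$ no subsequence is needed. Put $\kappa=1+r_1$, and take $M_t=e^{\kappa t}$, $\zeta_t=e_1$ and $\xi_t(y)=\sum_ke^{(r_k-r_1)t}y_ke_k^*$. By \eqref{eq:echelon}, $y_k=0$ when $r_k>r_1$, so $\xi_t$ converges exponentially fast to a nonzero limit.

The derivative $\xi\circ\phi'(s)$ is nonzero for almost every $s$. Indeed, the gradient of a $C^1$ function vanishes almost everywhere on its zero set. So at almost every zero of $\xi\circ\phi'$, the map $\xi$ annihilates all derivatives of $\phi$ of orders $1,\dots,\ell$. This is impossible where those derivatives span $\cL_0$.

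\begin{prop}\label{prop:shrink}
Let $\Phi_i(s)=g_iu(\phi(s))h_i$, and assume \eqref{eq:conv}. Let $Q_i\subset Q_0$ be cubes shrinking to a point $s_*$ with $\xi\circ\phi'(s_*)\ne0$. Suppose that
\[
M_i\operatorname{diam}Q_i\to\infty,\qquad\Delta_\cO(\Phi_i,Q_i)\to\infty.
\]
Then the images $\mu_i$ of normalized Lebesgue measure on $Q_i$ under $s\mapsto\Phi_i(s)\Gamma$ converge to $\mu_X$.
\end{prop}

\begin{proof}
Pass to a subsequence with $\mu_i\to\mu$. By \eqref{eq:KM} and Mahler's criterion, $\mu$ is a probability measure. Put $w(y)=I_n+\zeta\otimes\xi(\phi'(s_*)y)$. Uniformly for $s\in Q_i$ and bounded $y$,
\begin{equation}\label{eq:shadow}
\Phi_i(s+y/M_i)=(w(y)+o(1))\Phi_i(s).
\end{equation}
Since $1/M_i=o(\operatorname{diam}Q_i)$, the measure $\mu$ is invariant under the group $W=\{w(y)\}$. By Lemma~\ref{lem:ratner}, it suffices to show that $\mu(Y)=0$.

We may assume that $\sigma=\|\xi(\partial_1\phi(s_*))\|>0$. Fix $L$, and put $L'=2L/\sigma$. Let $\cJ_i$ be the dyadic generation of $Q_i$ with side in $(L'/M_i,2L'/M_i]$. Moving $s$ by $\pm L/(\sigma M_i)$ in the first coordinate shows that $(Q_i,\cJ_i)$ is $L$-stretched by $\Phi_i$ for large $i$. Let $\pi_\cS(R,L)$ be the upper limit, as $i\to\infty$, of the proportion of $J\in\cJ_i$ with $\Delta_\cS(\Phi_i,J)\le R$.

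By Proposition~\ref{prop:avoid}, $\pi_{\cE\cup\Theta}(R,L)\to0$ as $L\to\infty$, for every $R$. Now apply Lemma~\ref{lem:cover} to $\Omega$. A crowded cube carries two nonproportional elements, so Lemma~\ref{lem:endo}(2) gives
\[
\pi_\Omega(R_0,L)\ll(R_0/R)^\alpha+\pi_{\cE\cup\Theta}(R',L).
\]
Letting $L\to\infty$ and then $R\to\infty$, we get $\pi_\cO(R_0,L)\to0$ as $L\to\infty$, for every $R_0$.

Let $Y(R_0)$ be the part of $Y$ where the fixed vector $g\cdot v$ can be chosen with norm less than $R_0$. It lies in the open set $U$ of points $g\Gamma$ for which some $v\in\cO$ satisfies $\|w(y)g\cdot v\|<R_0$ for all $|y|\le2L'$. Suppose that $i$ is large and $\Phi_i(s)\Gamma\in U$. By \eqref{eq:shadow}, the cube $J\in\cJ_i$ containing $s$ has $\Delta_\cO(\Phi_i,J)\le2R_0$. Hence
\[
\mu(Y(R_0))\le\liminf_i\mu_i(U)\le\pi_\cO(2R_0,L).
\]
Let $L\to\infty$ and then $R_0\to\infty$.
\end{proof}

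\subsection{Failure of equidistribution}

\begin{lem}\label{lem:trap}
Assume \eqref{eq:conv} and $M_i\to\infty$. Let $C,\eps>0$, and let $\Sigma\subset\cL$ be compact. There is a closed set $Z\subset X$ with $\mu_X(Z)<\eps$ such that $g_iu(\Sigma)h_i\Gamma\subset Z$ for all large $i$ with $\delta(g_i,h_i)\le C$. The same holds for the family $(a_t,I_n)$ as $t\to\infty$.
\end{lem}

\begin{proof}
Choose $y\in\cL_0$ with $N=\zeta\otimes\xi(y)\ne0$. Let $v_i\in\cV$ realize $\delta(g_i,h_i)\le C$. For $x\in\Sigma$, the polynomial $\rho\mapsto g_iu(x+\rho y)h_i\cdot v_i$ has degree at most two, and is bounded on $[-1,1]$ by a uniform constant $C'$. Its derivative at $0$ is therefore bounded. By \eqref{eq:expand}, the Lie algebra action of $N$ on $g_iu(x)h_i\cdot v_i$ tends to zero uniformly. So for each $\eps'>0$, the points in question eventually lie in
\[
Z_{\eps'}=\{g\Gamma:\|g\cdot v\|\le C'\text{ and }\|N(g\cdot v)\|\le\eps'\text{ for some }v\in\cV\}.
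\]
Since $\cV$ is discrete, these sets are closed and decrease to $Z_0$ as $\eps'\to0$. No $v\in\cV$ is fixed by $G$, and the conjugates of $N$ span $\mathfrak{sl}_n(\R)$. So each equation $N(g\cdot v)=0$ defines a proper subvariety of $G$, and $\mu_X(Z_0)=0$.
\end{proof}

\subsection{Proofs of the equidistribution theorems}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
We prove that the following are equivalent:
\[
\text{(a) equidistribution;}\qquad\text{(b) }\delta(g_i,h_i)\to\infty;\qquad\text{(c) }\delta_\cO(g_i,h_i)\to\infty.
\]
Clearly (b) implies (c). For the other implications we may pass to subsequences, and so assume \eqref{eq:conv}.

Suppose that (b) fails; we may assume that $\delta(g_i,h_i)$ is bounded. Choose a compact $\Sigma\subset\cL$ with $\lambda(\phi^{-1}\Sigma)\ge1/2$, and fix $x\in\Sigma$. If $M_i\to\infty$, Lemma~\ref{lem:trap} contradicts (a). Otherwise we may assume that $M_i$ converges, and that the points $g_iu(x)h_i\Gamma$ either diverge or converge. In the first case half of the mass escapes. In the second, half of the mass accumulates on a compact piece of one unipotent orbit, which is a null set. So (a) fails.

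Now assume (c). By Minkowski's theorem and \eqref{eq:expand}, $\delta_\cO(g_i,h_i)\ll1+M_i$. Hence $M_i\to\infty$. We can approximate $\lambda$ in total variation by convex combinations of normalized Lebesgue measures on admissible cubes on which $\xi\circ\phi'$ does not vanish. So assume that $\lambda$ is the normalized Lebesgue measure on one such cube $Q_0$.

By Lemma~\ref{lem:height}, $\Delta_\cO(\Phi_i,Q)\to\infty$ for every fixed subcube $Q$. Choose $j_i\to\infty$ so slowly that $2^{-j_i}M_i\to\infty$, and that the minimum of $\Delta_\cO(\Phi_i,Q)$ over dyadic subcubes of generation $j_i$ tends to infinity. Suppose that for some $f\in C_c(X)$ the average of $f(\Phi_i(s)\Gamma)$ over $Q_0$ stays at distance at least $\eps$ from $\int f\,d\mu_X$. Then so does its average over some cube $Q_i$ of generation $j_i$. A subsequence of these cubes shrinks to a point of $Q_0$, contradicting Proposition~\ref{prop:shrink}.
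\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
By (c), equidistribution holds if and only if $\delta_\cE(t)$, $\delta_\Theta(t)$ and $\delta_\Omega(t)$ all tend to infinity.

Condition (I) bounds $\delta_\cE(t)$. Conversely, if $\delta_\cE(t_i)$ is bounded and $t_i\to\infty$, Lemma~\ref{lem:descent} gives (I) at times $t_i'$, with a fixed constant. These times tend to infinity, because $|v|_{t'}\gg e^{-t'}$ for nonzero integer $v$. Lemma~\ref{lem:eigen} relates $\delta_\Theta$ to (II).

For $d=2$, formula \eqref{eq:wedge} relates $\delta_\Omega$ to (III). Suppose that $d\ge3$. Each $\chi_I$ is at least the exponent of $a_t$ on $e_I$. It exceeds that exponent by at least $1$ if $I$ meets $\{2,\dots,d\}$ and $1\notin I$. Every partition of $\{1,\dots,n\}$ into pairs contains such an $I$. Hence $1\le|\Pf\varpi|\ll e^{-t}|\varpi|_t^{n/2}$ for $\varpi\in\Omega$, and $\delta_\Omega(t)\to\infty$.
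\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:D}]
Suppose that $\delta(a_{t_i},I_n)\to\infty$ with $t_i\in\mathcal T$, and let $U\subset X$ be open and nonempty. The set of $s$ for which $a_{t_i}u(\phi(s))\Gamma\notin U$ for all large $i$ is null. Otherwise we could apply Theorem~\ref{thm:A} to a measure $\lambda$ carried by this set. This gives the first alternative. The second follows from Lemma~\ref{lem:trap}, since a bounded orbit segment is a compact null set.

Let $d=n-1$. Then $\delta_\Theta(t)\to\infty$ by Lemma~\ref{lem:II}, and $\delta_\Omega(t)\to\infty$ by the preceding proof. In degrees $k\ge2$ all the $\chi_I$ are positive. Suppose that $\delta(a_t,I_n)$ is bounded. By the equivalence of (b) and (c), for all large integers $t$ there is a primitive $v_t\in\Z^n$ with $|v_t|_t\ll1$. Then $|v_t\wedge v_{t+1}|_t\ll1$, which forces $v_t\wedge v_{t+1}=0$ for large $t$. So $\pm v_t$ is eventually a fixed vector $(\mathbf p,q)$. It satisfies $Aq+\mathbf p=0$, and thus $A$ is rational.
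\end{proof}

\section{Sharp conditions for Birkhoff genericity}\label{sec:birk}

In this section we prove Theorem~\ref{thm:C}. Proposition~\ref{prop:avoid} will control the vectors whose size on $B_\cL$ exceeds $e^{M\sqrt t}$, for a suitable constant $M$. The next two lemmas deal with the remaining ones. Times $t$ in these lemmas are positive integers. We write $\Phi_t(s)=a_tu(\phi(s))$.

\subsection{The critical exponent}

\begin{lem}\label{lem:critical}
If $\cL$ is extremal, then for every $M$ the set $\mathcal B=\{t:\delta_\cE(t)\le e^{M\sqrt t}\}$ has density zero.
\end{lem}

\begin{proof}
By extremality, $|v|_{t'}\ge e^{-o(t)}$ uniformly for nonzero $v\in\Z^n$ and $0\le t'\le t$. Lemma~\ref{lem:descent} then has two consequences. First,
\begin{equation}\label{eq:lower}
\delta_\cE(t)\ge e^{-o(t)}.
\end{equation}
Second, for $t\in\mathcal B$ the time $t'$ in that lemma satisfies $t-t'=o(t)$. So for $t\in\mathcal B$ there is a nonzero $v_t\in\Z^n$ with $|v_t|_t\le e^{o(t)}$.

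Suppose that $\mathcal B_i=\mathcal B\cap[T_i,2T_i]$ has at least $\rho T_i$ elements, where $\rho>0$ and $T_i\to\infty$. For an open interval $S$ with rational endpoints, let $E_i(S)$ be the span of the $v_t$ with $t\in\mathcal B_i\cap T_iS$. After passing to a subsequence, $\dim E_i(S)$ is eventually equal to a constant $k(S)$, for each $S$. Put $k(x)=\min_{S\ni x}k(S)$ for $x\in[1,2]$.

The set $Z=\{x:k(x)\ge1\}$ is closed. By compactness, each neighbourhood of $Z$ contains $T_i^{-1}\mathcal B_i$ for large $i$. Hence $|Z|\ge\rho$. So for some $k\ge1$ the set $\{x:k(x)=k\}$ is uncountable, and it contains one of its accumulation points $x$. Choose $S\ni x$ with $k(S)=k$, and then $y\in S\setminus\{x\}$ with $k(y)=k$.

Let $S_x,S_y\subset S$ be rational intervals of length at most $\eps$, containing $x$ and $y$ respectively. By the definition of $k(x)$ and $k(y)$,
\[
E_i(S_x)=E_i(S)=E_i(S_y)\qquad\text{for large }i.
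\]
So $E_i(S)$ has a basis of integer vectors with $|v|_{xT_i}\le e^{2\eps T_i}$, and another with $|v|_{yT_i}\le e^{2\eps T_i}$. Since $\det\tilde a_t\ge e^t$, taking the determinant rules out $k=n$ for small $\eps$. Let $w_i\in\cE$ be a primitive Pl\"ucker vector of $E_i(S)$. Taking exterior products of the two bases gives
\[
|w_i|_{xT_i},\ |w_i|_{yT_i}\ll e^{2n\eps T_i}.
\]
All exponents in \eqref{eq:wedge} have absolute value at least $c$. Therefore
\[
|w_i|_{(x+y)T_i/2}\ll e^{(2n\eps-c|x-y|/2)T_i}.
\]
For small $\eps$ this contradicts \eqref{eq:lower}.
\end{proof}

\subsection{Approximation over number fields}

\begin{lem}\label{lem:liouville}
Assume condition \textup{(4)} of Theorem~\ref{thm:C}. Fix $M,R_0\ge1$ and a polynomial $p$ with a real root $\beta$. For almost every $s\in Q_0$, the set of $t$ for which some $\theta\in\Theta$ with minimal polynomial $p$ satisfies
\[
N_t(\theta,\beta)\le e^{M\sqrt t}\qquad\text{and}\qquad\|\Phi_t(s)\cdot\theta\|\le R_0
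\]
has density zero.
\end{lem}

\begin{proof}
Write $N_t(\theta)=N_t(\theta,\beta)$, and let constants depend on $p$, $M$ and $R_0$. Call $(\theta,t)$ \emph{relevant} if $\theta$ has minimal polynomial $p$, $N_t(\theta)\le e^{M\sqrt t}$, and $t$ exceeds a large constant.

\emph{Step 1: few matrices are relevant.} Suppose that $N_t(\theta),N_t(\theta')\le e^{ct/2}$, and put $\psi=\theta-\theta'$. For each $k$,
\[
|\psi e_k|_t=|(\tilde a_t\bar\psi\hat a_t)\,\hat a_t^{-1}u_Ae_k|\ll e^{-ct/2}.
\]
By extremality, $\psi=0$ if $t$ is large. The function $\log N_t(\theta)$ is $2$-Lipschitz in $t$. So relevant pairs $(\theta,t)$ and $(\theta',t')$ with $t\le t'\le(1+c/8)t$ have $\theta=\theta'$. Thus only $O(1)$ matrices are relevant at times in $[T,2T]$.

For each of them, the real $t\in[T,2T]$ with $N_t(\theta)\le e^{M\sqrt{2T}}$ form an interval. Remove pieces of length $O(\sqrt T)$ from both its ends. On the rest, every term of $N_t(\theta)$ with nonzero exponent is at most $1$. After discarding a set of times of density zero, we may assume this for all relevant pairs.

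\emph{Step 2: the terms with exponent zero.} These are the terms $(j,k)$ with $j>d$ and $r_j=r_k$. Note that $\bar\theta_{jk}=\theta_{jk}$ for $j>d$ and $k\le d$. Put
\[
b(\theta)=\max\{|\theta_{j1}|:j>d,\ r_j=r_1\},
\]
with $b(\theta)=0$ if there is no such $j$. If $\|\Phi_t(s)\cdot\theta\|\le R_0$, then \eqref{eq:factor} and \eqref{eq:entry} give
\begin{equation}\label{eq:local}
e^{(r_k-r_j)t}\,|\bar\theta_{jk}-\theta_{j1}x_k|\ll1\qquad(j>d,\ k\ge2).
\end{equation}
Here $x_k=\phi_k(s)$ for $k\le d$, and $x_k=0$ for $k>d$. If $r_j<r_1$, then $|\theta_{j1}|\le1$ by Step 1. Since $r_k\le r_1$ for $k\le d$, it follows that $N_t(\theta)\ll1+b(\theta)$. By (4), it now suffices to prove that, for almost every $s$, $b(\theta)$ is bounded over the relevant pairs satisfying \eqref{eq:local}.

\emph{Step 3: suppose that $r_k>r_1$ for some $k$.} Then $k>d$, and $A_{ik}=0$ for $i\ge2$. Let $j>d$ with $r_j=r_1$. For a relevant pair,
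\[
|\theta_{j1}|\le e^{M\sqrt t},\qquad|\bar\theta_{jk}|\le e^{M\sqrt t-(r_k-r_1)t},\qquad\bar\theta_{jk}=\theta_{jk}-\theta_{j1}A_{1k}.
\]
The integer vector $v=\theta_{j1}e_k-\theta_{jk}e_1$ has $u_Av=\theta_{j1}e_k-\bar\theta_{jk}e_1$. At the time $t'=(r_k-r_1)t/2$ we get $|v|_{t'}\le e^{M\sqrt t-ct'}$. Extremality forces $v=0$. Hence $b(\theta)=0$.

\emph{Step 4: suppose that $r_1$ is the largest weight.} Choose $k$ with $2\le k\le d$ and $r_k=r_1$. Put $P(\theta)=(\theta e_1,\theta e_k)\in\Z^{2n}\setminus\{0\}$. For a relevant pair and $i\in\{1,k\}$, the first $d$ coordinates of $u_A\theta e_i-\beta e_i$ are at most $e^{-t}$ in absolute value, and the others are at most $e^{M\sqrt t}$. In particular, $|P(\theta)|\ll e^{M\sqrt t}$.

Let $(\theta,t)$ and $(\theta',t')$ be relevant, with $t\le t'$ and $P(\theta)\ne P(\theta')$. One of the vectors $v=(\theta-\theta')e_i$ is nonzero, and it satisfies
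\[
|v|_{t/2}\le\max(2e^{-t/2},\,e^{-ct/2}|v|).
\]
By extremality, $|v|\ge e^{ct/4}$. Hence $|P(\theta')|\ge2|P(\theta)|$. So the distinct values $P$ satisfy $\sum|P|^{-\alpha}<\infty$.

Since $r_k\ge r_j$ for all $j$, condition \eqref{eq:local} implies
\[
\max_{j>d}|\theta_{jk}-\theta_{j1}\phi_k(s)|\ll1.
\]
The left side is a good function of $s$, determined by $P=P(\theta)$. Its supremum on $Q_0$ is $\gg|P|$ when $|P|$ is large. Indeed, $\phi_k$ is nonconstant, and the first $d$ coordinates of $\theta e_i$ are determined up to $O(1)$ as linear functions of the others. So the inequality holds on a set of measure $\ll|P|^{-\alpha}$. By the Borel--Cantelli lemma, for almost every $s$ it holds for only finitely many $P$. Since $b(\theta)\le|P|$, we are done.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:C}}
Clearly (1) implies (2), and it implies (3) by dominated convergence. By Lemma~\ref{lem:trap}, each of (2) and (3) implies that $\{t:\delta(a_t,I_n)\le C\}$ has density zero for every $C$. This gives the assertion about (II) in (4). It also gives extremality: if $|v|_t\le e^{-\eps t}$, then $|v|_{t'}\le1$ for all $t'\in[t,(1+\eps)t]$. The description of (4) for equal weights follows from Lemma~\ref{lem:II}.

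It remains to deduce (1) from (4). Let $\xi=\lim\xi_t$. After relabelling the coordinates of $B$, it suffices to treat an admissible cube $Q_0$ on which $\xi(\partial_1\phi)$ does not vanish. Let $t$ range over large integers. Let $\cJ_t$ be the dyadic generation of $Q_0$ with side in $(\frac12e^{\sqrt t-\kappa t},e^{\sqrt t-\kappa t}]$. Write $J_t(s)$ for the cube of $\cJ_t$ containing $s$. We claim that for almost every $s$ and every $R_0$,
\begin{equation}\label{eq:claim}
\{t:\Delta_\cO(\Phi_t,J_t(s))\le R_0\}\quad\text{has density zero.}
\end{equation}

\emph{The vectors in $\cE\cup\Theta$.} Put $L=e^{\sqrt t/2}$. Partition $Q_0$ into dyadic cubes $Q$ of side $\asymp e^{-\sqrt t}$. Each $Q$, with its subcubes from $\cJ_t$, is $L$-stretched by $\Phi_t$. To see this, write $\xi(\partial_1\phi)=\sigma\eta$ at the centre of $Q$, with $\|\eta\|=1$. Move $s$ by $\pm Le^{-\kappa t}/\sigma$ in the first coordinate. Since $\phi$ is $C^2$, the error in \eqref{eq:stretch} is $O(L(e^{-\sqrt t}+\|\xi_t-\xi\|))$, which tends to zero.

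By \eqref{eq:compare}, there is $M$ such that $\delta_\cE(t)>e^{M\sqrt t}$ implies $\Delta_\cE(\Phi_t,Q)\ge L$ for every $Q$. Call such $t$ \emph{regular}. By Lemma~\ref{lem:critical}, the regular times have density one. Apply Proposition~\ref{prop:avoid} at these times. The exceptional proportions $e^{-\gamma\sqrt t/2}$ are summable. So for almost every $s$, every integer $R_0$ and all large regular $t$, we have $\Delta_\cE(\Phi_t,J_t(s))>R_0$. Moreover, every $\theta\in\Theta$ with $\|\theta\|_{\Phi_t,J_t(s)}\le R_0$ has $\|\theta\|_{\Phi_t,Q}\le L$, where $Q\supset J_t(s)$.

Such $\theta$ have finitely many minimal polynomials. By Lemmas~\ref{lem:height} and~\ref{lem:eigen}, they satisfy $N_t(\theta,\beta)\le e^{M'\sqrt t}$ for a real eigenvalue $\beta$ and a constant $M'$. Lemma~\ref{lem:liouville} now proves \eqref{eq:claim} with $\cE\cup\Theta$ in place of $\cO$.

\emph{The vectors in $\Omega$.} Fix such a point $s$, and let $\mathcal S$ be the set of $t$ with $\Delta_\Omega(\Phi_t,J_t(s))\le R_0$. The exponents of $a_t$ on $\bigwedge^2\R^n$ have absolute value at least $c$. If the same $\varpi\in\Omega$ serves at times $t<t'$, then
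\[
\|\Phi_{(t+t')/2}(s)\varpi\|\ll R_0e^{-c(t'-t)/2}.
\]
Since the Pfaffian is $G$-invariant and $|\Pf\varpi|\ge1$, we get $t'-t\le C_1$ for a constant $C_1=C_1(R_0)$.

Fix $C_2>C_1$. Suppose that $t,t'\in\mathcal S$ and $C_1<t'-t\le C_2$. As $J_{t'}(s)\subset J_t(s)$, two nonproportional elements of $\Omega$ have $\|\cdot\|_{\Phi_{t'},J_{t'}(s)}\le e^{C_2}R_0$. By Lemma~\ref{lem:endo}(2) and the previous part, such $t'$ form a set of density zero. Once they are removed, $\mathcal S$ has at most $C_1+1$ elements in each interval of length $C_2$. Letting $C_2\to\infty$ completes the proof of \eqref{eq:claim}.

\emph{Conclusion.} Let $f\in C_c^\infty(X)$ and $f_t(s)=f(\Phi_t(s)\Gamma)$. Let $\bar f_t(s)$ be the average of $f_t$ over $J_t(s)$. By Proposition~\ref{prop:shrink}, $\bar f_{t_i}(s)\to\int f\,d\mu_X$ along any sequence $t_i\to\infty$ with $\Delta_\cO(\Phi_{t_i},J_{t_i}(s))\to\infty$. So \eqref{eq:claim} gives
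\[
\frac1T\sum_{t\le T}\bar f_t(s)\to\int f\,d\mu_X\qquad\text{for almost every }s.
\]
Put $X_t=f_t-\bar f_t$, and let $t<t'$. On each cube of $\cJ_{t'}$, the function $X_{t'}$ has mean zero, and $X_t$ has oscillation $\ll_fe^{\sqrt{t'}-\kappa(t'-t)}$. Hence
\[
\Bigl|\int_{Q_0}X_tX_{t'}\Bigr|\ll_f\min\bigl(1,e^{\sqrt{t'}-\kappa(t'-t)}\bigr),
\qquad\text{so}\qquad
\int_{Q_0}\Bigl|\frac1T\sum_{t\le T}X_t\Bigr|^2\ll_fT^{-1/2}.
\]
The last bound is summable along $T=j^3$. Thus $\frac1T\sum_{t\le T}X_t\to0$ almost everywhere along this sequence, and then along all $T$, because the $X_t$ are uniformly bounded. Therefore $\frac1T\sum_{t\le T}f_t(s)\to\int f\,d\mu_X$ almost everywhere. Apply this to $y\mapsto\int_0^1f(a_\tau y)\,d\tau$, for a countable dense set of $f$. This proves (1).

Finally, let $d=n$ and $h\in G$. Formulas \eqref{eq:wedge} and \eqref{eq:matrix}, with $\bar v=h\cdot v$, give $\delta(a_t,h)\gg_he^{ct}$. Run the preceding proof with $\Phi_t(s)=a_tu(\phi(s))h$. All large times are regular, and by Lemma~\ref{lem:height} no $\theta$ with a given minimal polynomial has $\|\theta\|_{\Phi_t,Q}\le L$ for large $t$. So Lemmas~\ref{lem:critical} and~\ref{lem:liouville} are not needed, and the remaining steps do not involve the base point. \qed

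\end{document}
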